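\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,times}
\usepackage[all,cmtip]{xy}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\K}{\breve{K}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ob}{\breve{\mathcal{O}}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\bJ}{\mathbf{J}}
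\newcommand{\sT}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ind}{Ind}
\DeclareMathOperator{\cind}{c-Ind}
\DeclareMathOperator{\nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\newcommand{\CSsc}{\CS_{\mathrm{sc}}}

\title{Character Sheaves on $\GL_n$ over Local Fields\\ and a Non-abelian Form of Serre's Class Field Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Serre's class field theory identifies the characters of the Galois group of a complete discrete valuation field $\K$ with algebraically closed residue field $k$ with the multiplicative local systems on its group of units. We extend it to irreducible Galois representations of every dimension. We define supercuspidal character sheaves on the loop group of $\GL_n$ and construct a canonical bijection between them and the irreducible $n$-dimensional $\ell$-adic representations of $\gal_{\K}$. The field $k$ is any algebraically closed field of characteristic $p$, the field $\K$ may have either characteristic, and $p$ may divide $n$. The main step is to prove that the classical inertial Langlands correspondence is algebraic: in bounded depth, its graph over all finite residue fields of characteristic $p$ is a single constructible set. We also show that the traces of Frobenius of our sheaves are the characters of the supercuspidal representations given by the classical correspondence.
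\end{abstract}

\section{Introduction}
For a non-Archimedean local field $K$ with finite residue field $\kappa$, the local Langlands correspondence for $G=\GL_n$ \cite{LRS,HT,Hen00} is a bijection $\pi\mapsto\rec(\pi)$ from the irreducible supercuspidal representations of $G(K)$ to the irreducible $n$-dimensional representations of the Weil group $W_K$. The case $n=1$ is local class field theory.

Let now $\K$ be a complete discrete valuation field whose residue field $k$ is algebraically closed of characteristic $p>0$. Let $\Ob$ be its ring of integers and let $\ell\neq p$ be a prime. The units $\Ob^\times$ form a pro-algebraic group $L^+\G_m$ over $k$, and Serre's class field theory \cite{Ser61} amounts to an isomorphism
\begin{equation}\label{eq:serre}
\CS(L^+\G_m)\xrightarrow{\cong}\Hom_{\ell\text{-adic}}(\gal_{\K},\ql^\times),
\end{equation}
where $\CS$ stands for the group of multiplicative local systems. Deshpande and Wagh \cite{DW} extended (\ref{eq:serre}) to an inertial Langlands correspondence for all tori over $\K$, and compared it with the classical one. In this paper we treat the non-abelian problem. We describe the set $\Irr_n(\gal_{\K})$ of irreducible continuous $n$-dimensional $\ql$-representations of $\gal_{\K}$ by sheaves on the loop group $LG$.

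The role of $\Ob^\times$ is played by unit groups of orders. Let $t$ be a uniformizer, let $U_r=1+t^rM_n(\Ob)$, and let $G(\K)^0$ be the group of matrices whose determinant is a unit.

\begin{definition}\label{def:pair}
A \emph{pair} $P=(H,\Lc)$ of level $r\geq1$ consists of the unit group $H=\fR^\times$ of an $\Ob$-subalgebra $\fR\subset M_n(\Ob)$ containing $t^rM_n(\Ob)$, and a multiplicative local system $\Lc$ on $H/U_r$. An element $g\in G(\K)$ \emph{intertwines} $P$ with $P'=(H',\Lc')$ if $\Lc\cong{}^g\Lc'$ on $H\cap gH'g^{-1}$. We write $P\sim P'$ if some $g\in G(\K)^0$ does so. The pair $P$ is \emph{supercuspidal} if
\begin{itemize}
\item[(a)] $\Lc$ is non-trivial on the intersection of $H$ with the unipotent radical of every proper parabolic subgroup of $G(\K)$;
\item[(b)] every $g\in G(\K)^0$ which intertwines $P$ with itself lies in $H$.
\end{itemize}
\end{definition}

Induction with compact supports turns a supercuspidal pair into a complex $\Ac(P)$ on the neutral component $LG^\circ$. Since it is the analogue of a distribution, it is really a system of complexes $\Ac_R(P)$ on the quotients $LG^\circ/U_R$. We call these systems \emph{supercuspidal character sheaves}, and write $\CSsc(G_{\K})$ for the set of their classes up to isomorphism and shift. Two pairs give the same class if and only if $P\sim P'$ (Proposition \ref{prop:sheaf}). For $n=1$ we recover $\CS(L^+\G_m)$.

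If $k$ is not algebraic over $\F_p$, most representations of $\gal_{\K}$ do not come from any field with finite residue field, since wild ramification has moduli. In mixed characteristic $\K$ itself need not come from such a field. To reach these representations we show that the classical correspondence varies algebraically with the moduli.

Call an irreducible representation of $W_K$ \emph{totally ramified} if it is irreducible on inertia, and use the same term for the corresponding supercuspidal representation. In \S\ref{sec:families} we introduce a space $\Sb$ over $\F_p$ which parametrizes complete discrete valuation fields with a uniformizer. Over it we define constructible sets $X_{n,r}$ and $Y_{n,B}$. They parametrize, up to tame twists, the supercuspidal pairs of level $r$ and the irreducible Galois representations with ramification bounded by $B$. A point $x$ of $X_{n,r}$ over a finite field gives a local field $K$ and a totally ramified supercuspidal representation $\pi_x$ of $G(K)$, up to unramified twist. A point $y$ of $Y_{n,B}$ gives a totally ramified representation $\sigma_y$.

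\begin{theorem}\label{thm:main1}
For all $n,r,B$ there is a constructible subset $C\subset X_{n,r}\times_{\Sb}Y_{n,B}$, defined over $\F_p$, such that for every finite field $\kappa$ of characteristic $p$ and every $\kappa$-point $(x,y)$,
\[
\rec(\pi_x)\text{ and }\sigma_y\text{ are isomorphic on inertia}\iff (x,y)\in C.
\]
\end{theorem}

The sets $C$ have points over every algebraically closed field of characteristic $p$. These points give our main result.

\begin{theorem}\label{thm:main2}
For every $\K$ as above and every $n\geq1$ there is a canonical bijection
\[
\varphi:\CSsc(\GL_{n,\K})\xrightarrow{\cong}\Irr_n(\gal_{\K}).
\]
It is (\ref{eq:serre}) for $n=1$. It is compatible with twists, duals and central characters, with isomorphisms of valued fields, and with extensions of the residue field.
\end{theorem}

Theorem \ref{thm:precise} below is a more precise version, which includes a characterization of $\varphi$. Our last result compares $\varphi$ with $\rec$ through the sheaf-function correspondence. Let $K_f/K$ be the unramified extension of degree $f$, let $\pi_f$ be the base change of $\pi$ to $K_f$, and let $e_R$ be the Haar probability measure on the $R$-th congruence subgroup.

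\begin{theorem}\label{thm:main3}
Let $\K$ be the completed maximal unramified extension of a non-Archimedean local field $K$. For every totally ramified supercuspidal representation $\pi$ of $G(K)$ there is a supercuspidal character sheaf $\Ac(\pi)$, defined over $\kappa$, such that
\[
\tr\big(\Fr^f,\Ac_R(\pi)_g\big)=\tr\big(\pi_f(g)\pi_f(e_R)\big)\qquad\text{for all }f,R\geq1\text{ and }g\in G(K_f)^0.
\]
Taking representations up to unramified twist, we obtain a commutative square of bijections
\[
\xymatrix{
\{\text{totally ramified supercuspidal representations of }G(K)\}\ar[r]^-{\Ac}\ar[d]_{\rec}&\CSsc(G_{\K})^{\Fr}\ar[d]^{\varphi}\\
\{\text{totally ramified $n$-dimensional representations of }W_K\}\ar[r]^-{\mathrm{res}}&\Irr_n(\gal_{\K})^{\Fr}.}
\]
\end{theorem}

The proof of Theorem \ref{thm:main1} needs no explicit description of $\rec$. We show that the $\eps$-factors of pairs, on both sides, depend only on Frobenius classes in finite covers of the parameter spaces. By the converse theorem and induction on $n$, the same is then true of the graph of $\rec$. A base change argument shows that the inertial graph is stable under extension of $\kappa$. Over a suitable extension the Frobenius classes become trivial, and so the graph is constructible.\\

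\noindent{\bf Related works.} For tori, see \cite{DW} and the categorical results of \cite{Fu}. Condition (a) of Definition \ref{def:pair} is the geometric supercuspidality of Sawin and Templier \cite{ST}, who build on \cite{Yun}. Condition (b) is the geometric Mackey condition of Boyarchenko and Drinfeld \cite{BD}. For tame data, geometric types and character sheaves on parahoric subgroups and loop Lie algebras of general reductive groups are constructed in \cite{CR,BC,INY,NY}. These works do not give a correspondence with arbitrary wildly ramified Galois representations. Our induction through the converse theorem follows the pattern used in \cite{Gan,ABPS} to compare close local fields; there the residue field is fixed.

\begin{remark}
Unlike \cite{DW}, we use the classical correspondence as an input. We do not give equations for $C$, and we treat only $\GL_n$. If $k$ has characteristic $0$, both sides of Theorem \ref{thm:main2} are empty for $n>1$.
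\end{remark}

The paper is organized as follows. After fixing notation in \S\ref{sec:not}, we collect facts on multiplicative local systems in \S\ref{sec:mult} and define the sheaves $\Ac(P)$ in \S\ref{sec:pairs}. The parameter spaces are constructed in \S\ref{sec:families}, and pairs over finite fields are studied in \S\ref{sec:finite}. The three theorems are proved in \S\ref{sec:proofs}. Appendix \ref{app:frob} deals with functions on points over finite fields. Appendix \ref{app:conv} contains the form of the converse theorem that we need.

\section{Preliminaries}
\subsection{Notations and conventions}\label{sec:not}
We fix an isomorphism $\ql\cong\mathbb C$; on inertia, $\rec$ does not depend on it \cite[\S7]{Hen01}. We also fix an injective character $\psi_0$ of $\Q_p/\Z_p$. All schemes are perfect, and groups such as $\fR^\times$ are pro-algebraic through the Greenberg functor. For $LG$ in mixed characteristic see \cite{Zhu}. The sign in (\ref{eq:serre}) is chosen to agree with $\rec$, as is possible by \cite[Thm.~1.3]{DW}.

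The symbols $t$, $U_r$ and $G(\cdot)^0$ are used over every complete discrete valuation field. We write $[u]$ for Teichm\"uller lifts and $\G_m\subset LG$ for the group of Teichm\"uller scalars. A set of invertible matrices is \emph{bounded} if the entries of its elements and of their inverses have valuation bounded below. The standard Iwahori order is $\fA$, its normalizer is $\fK$, and $I^1=1+\operatorname{rad}\fA$. The residue field of $K_f$ is $\kappa_f$, and $q=|\kappa|$.

Recall that $\rec$ preserves $\eps$-factors of pairs, twists and duals. It takes central characters to determinants, and depth to slope (the Swan conductor divided by the dimension).

Let $\sigma$ be an irreducible representation of $\gal_{\K}$, or a totally ramified representation of $W_K$, of dimension $n$. Wild inertia acts through a finite $p$-group and tame inertia is procyclic, so $\sigma$ is multiplicity free on wild inertia. Clifford theory gives
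\begin{equation}\label{eq:clifford}
\sigma=\ind_F\sigma^F,
\end{equation}
where $F$ is a totally ramified extension whose degree is the prime-to-$p$ part of $n$, and $\sigma^F$ is irreducible on wild inertia. The pair $(F,\sigma^F)$ is unique up to conjugacy. We note three consequences.
\begin{itemize}
\item[(C1)] On inertia, $\sigma\otimes\chi\cong\sigma$ for every tame character $\chi$ with $\chi^n=1$.
\item[(C2)] If $\rho$ is of the same kind and $\dim\rho<n$, then wild inertia has no invariants in $\sigma\otimes\rho$.
\item[(C3)] If $\det\sigma$ has finite order, then the image of $\sigma$ is finite, of order bounded in terms of $n$, the order of $\det\sigma$ and the order of the image of wild inertia.
\end{itemize}
For (C3), a bounded power of a lift of a generator of tame inertia centralizes the image of wild inertia. It is therefore a scalar, of bounded order. This bounds the image of inertia, and the same argument then applies to a Frobenius element.

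We call $\sigma$ \emph{normalized} if $\det\sigma$ has $p$-power order on inertia.

\subsection{Multiplicative local systems}\label{sec:mult}
A multiplicative local system on a connected group is equivariant under conjugation. If it is non-trivial, its cohomology with compact supports vanishes. More generally, the same holds for any complex on a variety which is equivariant against it.

Let $H$ be a connected affine group over $\kappa$, and let $\Lc$ be a $\Fr$-invariant multiplicative local system on it. We say that $\Lc$ is defined over $\kappa$. Its trace functions, normalized at $1$, are characters $\theta_f$ of $H(\kappa_f)$. If $H$ is commutative, every character of $H(\kappa)$ occurs as $\theta_1$, and $\theta_f=\theta_1\circ\nm$ (see \cite[\S2.3]{DW}).

\begin{lemma}\label{lem:mult}
(i) If $\theta_1$ is trivial, then $\Lc$ is trivial.

(ii) If $h\in H(\bar\kappa)$ and $g=h^{-1}\Fr(h)\in H(\kappa_f)$, then $\gamma=\Fr^f(h)h^{-1}$ lies in $H(\kappa)$ and $\theta_f(g)=\theta_1(\gamma)$.

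(iii) Let $H=AV$, where $V$ is normal and $A$, $V$, $A\cap V$ are connected $\kappa$-subgroups. Let $\Lc_A,\Lc_V$ be multiplicative local systems on $A,V$ defined over $\kappa$. Suppose that their trace functions agree on $(A\cap V)(\kappa)$, and that $A(\kappa_f)$ fixes the trace function of $\Lc_V$ on $V(\kappa_f)$ for every $f$. Then they extend to a multiplicative local system on $H$ defined over $\kappa$.
\end{lemma}
\begin{proof}
The pull-back of $\Lc$ under the Lang map is trivial, so $\Lc$ has finite order. It therefore comes from a connected central extension $\tilde H$ of $H$ by a finite group $\mu\subset\ql^\times$. The Frobenius lifts to $\tilde H$ and is trivial on $\mu$. We can choose the embedding of $\mu$ so that $\theta_f(g)=\tilde g^{-1}\Fr^f(\tilde g)$ for any lift $\tilde g$. By Lang's theorem for $\tilde H$, the image of $\theta_1$ is $\mu$. This gives (i).

For (ii), lift $h$ and define $\tilde g,\tilde\gamma$ by the same formulas. Then $\Fr(\tilde\gamma)=\Fr^f(\tilde h)\Fr^f(\tilde g)\tilde g^{-1}\tilde h^{-1}=\theta_f(g)\tilde\gamma$.

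In (iii), the trace functions of $\Lc_A\boxtimes\Lc_V$ on $A\ltimes V$ are characters. So this local system is multiplicative, by Chebotarev's theorem. By (i) it is trivial on the connected kernel of $A\ltimes V\to H$, and hence it descends.
\end{proof}

\subsection{Supercuspidal pairs and their character sheaves}\label{sec:pairs}
Unit groups of orders are connected, and an intersection of two orders is an order. The intersection of $\fR^\times$ with a unipotent radical of a parabolic subgroup, or with a conjugate of $U_R$, has the form $1+\mathfrak n$ for an $\Ob$-module $\mathfrak n$. Thus all these intersections are connected.

\begin{lemma}\label{lem:bound}
Let $(H,\Lc)$ be a supercuspidal pair, with $H=\fR^\times$.

(i) The ring $\fR$ is local. So $H=\G_m\times H^+$, where $H^+=1+\fh$ and $\fh=\operatorname{rad}\fR$.

(ii) If $\Lc$ is trivial on $H\cap g^{-1}U_Rg$, then consecutive elementary divisors of $g$ have valuations differing by less than $R$.
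\end{lemma}
\begin{proof}
If $\fR$ is not local, it contains an idempotent $e\neq0,1$. Let $u\in k\setminus\{0,1\}$. Conjugation by $[u]e+1-e\in H$ acts on $1+e\fR(1-e)\cong e\fR(1-e)$ as multiplication by $[u]$, and preserves $\Lc$. So on this group the pull-back of $\Lc$ by the automorphism $1-[u]$ is trivial. This contradicts (a).

For (ii) we use a standard argument (cf.\ \cite{FLM}). Write $g=g_1t^\lambda g_2$ with $g_1,g_2\in G(\Ob)$ and $\lambda_1\geq\dots\geq\lambda_n$. Suppose that $\lambda_i-\lambda_{i+1}\geq R$, and let $N_i$ be the upper unipotent radical of type $(i,n-i)$. Then $g^{-1}U_Rg$ contains $g_2^{-1}N_i(\Ob)g_2$, which contains $H\cap g_2^{-1}N_i(\K)g_2$. This contradicts (a).
\end{proof}

By (ii), the elements intertwining two supercuspidal pairs of level $r$ are bounded modulo the centre, in terms of $n$ and $r$ only. Conditions (a) and (b) do not involve $\Lc|_{\G_m}$. We call the pair \emph{normalized} if this restriction is trivial.

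We now define $\Ac_R(P)$. Let $\Omega\subset LG^\circ/H$ be a large bounded closed subscheme, and take $R'\geq R$ with $U_{R'}\subset xU_rx^{-1}$ for all $xH\in\Omega$. Put
\[
Z_\Omega=\{(gU_{R'},xH):xH\in\Omega,\ x^{-1}gx\in H\}\xrightarrow{\ \mathrm{pr}\ }LG^\circ/U_R.
\]
This space carries a local system with stalks $\Lc(x^{-1}gx)$. With $\delta=\dim U_R/U_{R'}$, we set
\begin{equation}\label{eq:sheaf}
\Ac_R(P)=\mathrm{pr}_!\,\Lc(x^{-1}gx)[2\delta](\delta).
\end{equation}
This does not depend on $R'$. The group $U_R\cap xHx^{-1}$ acts on the fibre over $(gU_R,xH)$ by right multiplication on $g$. Hence $xH$ contributes nothing unless $\Lc$ is trivial on $H\cap x^{-1}U_Rx$. Such points $xH$, which we call \emph{relevant}, are bounded by Lemma \ref{lem:bound}. So (\ref{eq:sheaf}) is independent of $\Omega$ once $\Omega$ contains them. We identify two systems $(\Ac_R)$ and $(\Ac'_R)$ if there is an integer $i$ with $\Ac_R\cong\Ac'_R[i]$ for all $R$.

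\begin{proposition}\label{prop:sheaf}
For supercuspidal pairs, $\Ac(P)=\Ac(P')$ if and only if $P\sim P'$.
\end{proposition}
\begin{proof}
For large $R$, compute $R\Gamma_c(H'/U_R,\Ac_R(P)\otimes\Lc'^{-1})$ by projecting to $\Omega$. The fibre over $xH$ contributes only if $x$ intertwines $P'$ with $P$. So this complex vanishes unless $P\sim P'$. For $P=P'$ only the base point contributes, and the complex is non-zero. This proves one implication.

Conversely, after conjugating $P'$ we may assume that $\Lc$ and $\Lc'$ agree on $H\cap H'$. (The conjugate need not lie in $G(\Ob)$, but this does not affect (\ref{eq:sheaf}).) They glue to local systems $\Mc$ on $HH'$ and $\Mc'$ on $H'H$. Consider
\[
\mathcal Z=\{(gU_{R'},xH,x'H'):x^{-1}x'\in HH',\ x'^{-1}gx\in H'H\},\qquad \mathcal F=\Mc(x^{-1}x')\otimes\Mc'(x'^{-1}gx).
\]
Push $\mathcal F$ forward along the map which forgets $x'$. As a function of $x^{-1}gx$, the result is $(H,\Lc)$-equivariant on both sides. By (b) it is supported where $x^{-1}gx\in H$. There the fibres are copies of the affine space $H/(H\cap H')$, and $\mathcal F$ is the pull-back of $\Lc(x^{-1}gx)$. So the part of $\mathcal Z$ with $xH\in\Omega$ computes $\Ac_R(P)$, up to a shift independent of $R$. In the same way, the part with $x'H'\in\Omega'$ computes $\Ac_R(P')$.

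For $\Omega'$ large, the first part is closed in the second. On the complement $xH$ is not relevant, and the action of $U_R\cap xHx^{-1}$ shows that the complement contributes nothing.
\end{proof}

\subsection{Families of fields, pairs and Galois representations}\label{sec:families}
Let $\Sb$ be the space of sequences $a=(a_1,a_2,\dots)$. For a perfect field $\kappa$ of characteristic $p$ and $a\in\Sb(\kappa)$, put
\[
\Oc_a=W(\kappa)[[t]]\Big/\Big(p-\sum_{i\geq1}[a_i]t^i\Big),\qquad K_a=\Oc_a[1/t].
\]
Every complete discrete valuation field with residue field $\kappa$ and uniformizer $t$ is $K_a$ for a unique $a$; the case $a=0$ is $\kappa((t))$. Each element of $K_a$ is uniquely a sum $\sum[u_i]t^i$, and we call the $u_i$ its \emph{digits}. Each digit of a sum or product in $\Oc_a$ is a universal perfect polynomial in finitely many digits of the arguments and finitely many $a_i$.

A \emph{constructible} subset of $\Sb\times\mathbb A^m$ will always be defined over $\F_p$ by conditions on finitely many coordinates. A statement about elements of bounded valuation, taken modulo a bounded power of $t$, is a first-order statement about finitely many digits. Over algebraically closed fields it defines a constructible set, by Chevalley's theorem. We will use the following form of the Lefschetz principle.
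\begin{itemize}
\item[(L)] A constructible set with no points over finite fields is empty.
\end{itemize}

\noindent{\bf Pairs.} Fix $n,r$ and put $l=n^2r$. Let $E(\alpha,T)=\exp\big(\sum_{j\geq0}\mathrm F^j(\alpha)T^{p^j}/p^j\big)$, where $\mathrm F$ is the Witt vector Frobenius. This Artin--Hasse series lies in $1+\alpha T+T^2W[[T]]$, and it takes sums in $\alpha$ to products.

Consider tuples $x=(a,x_1,\dots,x_d,b_1,\dots,b_d)$ with $d\leq l$, $x_i\in M_n(\Oc_a/t^r)$ and $b_i\in W_l$. Let $A_i=\sum_{j>i}\Oc_ax_j$. We require that $A_i$ has length $d-i$, that $t\in A_0$, and that $A_0A_{i-1}+A_{i-1}A_0\subset A_i$. Let $\fh$ be the inverse image of $A_0$ in $M_n(\Oc_a)$, and let $H=(\Oc_a+\fh)^\times$. Filtering by the groups $1+A_i$, we see that
\[
\mathbb A^d\to H^+/U_r,\qquad (u_i)\mapsto E([u_1],x_1)\cdots E([u_d],x_d)
\]
is an isomorphism of schemes. Let $\Lc_x$ be the Artin--Schreier--Witt sheaf attached to $\psi_0$ and the map $\sum b_i[u_i]$ to $W_l$, extended trivially along $\G_m$. We define $X_{n,r}$ to be the set of $x$ for which $\Lc_x$ is multiplicative and $P_x=(H,\Lc_x)$ is supercuspidal.

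\begin{lemma}\label{lem:X}
The set $X_{n,r}$ and the relation $P_x\sim P_{x'}$ are constructible. Every normalized supercuspidal pair of level $r$ is some $P_x$. If the pair is defined over a finite field $\kappa$, we can take $x\in X_{n,r}(\kappa)$.
\end{lemma}
\begin{proof}
In a family of connected varieties, the locus where a given finite \'etale cover is geometrically trivial is constructible \cite[9.7.9]{EGA}. This applies to multiplicativity. In (a) it suffices to consider the conjugates of the standard unipotent radicals by $G(\Ob)$, and the condition depends on the conjugating element only modulo $t^r$. Given (a), the proof of Lemma \ref{lem:bound}(ii) bounds the elements $g$ which matter for (b) and for $\sim$, and only $gU_r$ matters. So all the conditions are constructible.

Given a pair, refine the filtration of $\fh/t^rM_n(\Ob)$ by its powers to a composition series, and choose generators $x_i$ of the factors. The map $\alpha\mapsto E(\alpha,x_i)$ is a homomorphism $W_l\to H^+/U_r$. By the self-duality of $W_l$ \cite[\S8]{Ser60}, the pull-back of $\Lc$ is the sheaf attached to $\alpha\mapsto b_i\alpha$ for a unique $b_i$. By multiplicativity, $\Lc\cong\Lc_x$. All choices can be made over $\kappa$ if the pair is defined there.
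\end{proof}

\noindent{\bf Galois representations.} Let $\Phi\in\Oc_a[T]$ be monic, with discriminant of valuation at most $B$, and let $j>B$. By Hensel's lemma, a solution of $\Phi\equiv0\bmod t^{j+B}$ in a finite flat $\Oc_a$-algebra is congruent modulo $t^j$ to a unique root of $\Phi$. In particular, the ring $\Oc_a[T]/\Phi$ is unchanged if we discard the digits of $\Phi$ beyond $t^{2B}$. Hence separable extensions of bounded degree and discriminant, the maps between them, and the effect of these maps to any fixed precision, are all described by finitely many digits. We call such extensions \emph{bounded}.

Let $\Gamma$ run over representatives of the finitely many conjugacy classes of subgroups of $\GL_n(\ql)$ of order at most $B$. Consider the data $y$ consisting of a point $a$, a group $\Gamma$, a truncated polynomial $\Phi$ as above such that $\Oc_a[T]/\Phi$ is regular, and an action of $\Gamma$ on this ring which makes $K_a[T]/\Phi$ a $\Gamma$-Galois algebra. They define a representation $\sigma_y$ of $\gal_{K_a}$. Let $Y_{n,B}$ be the set of $y$ for which $\sigma_y$ is irreducible on inertia and normalized.

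These conditions are first-order and insensitive to extensions of the residue field, so $Y_{n,B}$ is constructible. The relation ``$\sigma_y\cong\sigma_{y'}$ on inertia'' is also constructible, because it can be tested in a bounded compositum. By (C3), every normalized element of $\Irr_n(\gal_{\K})$ occurs for some $B$. The conductor-discriminant formula shows that $\sigma_y$ has slope at most $B$. Conversely:

\begin{lemma}\label{lem:Y}
Given $n,r,M$ there is a $B$ with the following property. For every finite field $\kappa$ and $a\in\Sb(\kappa)$, every normalized totally ramified $n$-dimensional representation $\sigma$ of $W_{K_a}$ with slope at most $r$ and $(\det\sigma)^M=1$ is $\sigma_y$ for some $y\in Y_{n,B}(\kappa)$.
\end{lemma}
\begin{proof}
The image $\Gamma$ is finite. By Jordan's theorem it has an abelian normal subgroup of index $j$ bounded in terms of $n$. Over the corresponding field, $\sigma$ is a sum of characters of Swan conductor at most $jr$. By class field theory these have order at most $p^{jr}$ on wild inertia. So the image of wild inertia has bounded order, and by (C3) so does $\Gamma$. The conductor-discriminant formula then bounds the discriminant.
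\end{proof}

\subsection{Supercuspidal pairs over finite fields}\label{sec:finite}
Here $K$ has finite residue field $\kappa$, and $\K$ is its completed maximal unramified extension. A $\Fr$-stable pair $(H,\Lc)$ gives characters $\theta_f$ of the compact open subgroups $H(\kappa_f)\subset G(K_f)$. By Lemma \ref{lem:mult}(i), an element of $G(K_f)$ intertwines two such pairs if and only if it intertwines their characters.

The next proof adapts Kottwitz's argument for unit elements of Hecke algebras \cite{Kot}.

\begin{lemma}\label{lem:bc}
If an irreducible supercuspidal representation $\pi$ contains $\theta_1$, then $\pi_f$ contains $\theta_f$.
\end{lemma}
\begin{proof}
Suppose first that $K$ has characteristic $0$. After an unramified twist $\pi$ is tempered. We prove the assertion for all tempered $\pi$, so we may take $f$ prime. There is an operator $I$ extending $\pi_f$ to $G(K_f)\rtimes\langle\Fr\rangle$ such that the twisted character at $g$ equals $\Theta_\pi(\gamma)$, whenever $\gamma\in G(K)$ is regular semisimple and conjugate to $g\Fr(g)\cdots\Fr^{f-1}(g)$ (\cite[Ch.~1, Thm.~6.2]{AC} and \cite[VII.2.6]{HT}). Both characters are given by locally integrable functions \cite{Clo}.

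For $g\in H(\kappa_f)$, choose $h$ with $g=h^{-1}\Fr(h)$ and put $\gamma=\Fr^f(h)h^{-1}$. Then $h^{-1}\gamma h=g\Fr(g)\cdots\Fr^{f-1}(g)$. On each connected group $H/U_j$, the assignment $g\mapsto\gamma$ is Shintani's bijection from twisted classes over $\kappa_f$ to classes over $\kappa$, and it preserves the orders of centralizers \cite[Ch.~I]{DM}. It therefore respects the Haar probability measures on the spaces of classes. By Lemma \ref{lem:mult}(ii),
\[
\tr\big(I\mid\pi_f^{\theta_f}\big)=\int_{H(\kappa)}\Theta_\pi(\gamma)\theta_1(\gamma)^{-1}d\gamma=\dim\pi^{\theta_1}\neq0.
\]

Now let $K$ have characteristic $p$, and let $r$ be the level of the pair. Choose $K'$ of characteristic $0$ with $\Oc_{K'}/t'^j\cong\Oc_K/t^j$ for a large $j$. The pair depends only on $\Oc_K/t^r$, so it can be viewed over $K'$. Kazhdan's isomorphism matches the irreducible representations with $U_r$-fixed vectors over $K$ and $K'$, and preserves the $G(\Oc_K/t^r)$-module of fixed vectors. By \cite[Thm.~1.3]{ABPS}, it corresponds under $\rec$ to Deligne's isomorphism of quotients of Weil groups. The same holds for $K_f$ and $K'_f$, and Deligne's isomorphism respects unramified extensions. This reduces us to the first case.
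\end{proof}

\begin{proposition}\label{prop:type}
Let $P$ be a supercuspidal pair defined over $\kappa$.

(i) The irreducible representations $\pi$ of $G(K)$ containing $\theta_1$ form one orbit under unramified twists. They are totally ramified and supercuspidal, $\dim\pi^{\theta_1}=1$, and $\pi|_{G(K)^0}\cong\cind_{H(\kappa)}^{G(K)^0}\theta_1$.

(ii) The restriction $\sigma(P)$ of $\rec(\pi)$ to inertia does not change if $\kappa$ is replaced by $\kappa_f$.

(iii) We have $\sigma(P)\cong\sigma(P')$ if and only if $P\sim P'$.
\end{proposition}
\begin{proof}
Such a $\pi$ exists, as a quotient of $\cind_{H(\kappa)}^{G(K)}\theta_1$. A matrix coefficient formed from $\theta_1^{\pm1}$-eigenvectors is supported on the intertwining set, which is compact modulo the centre. So $\pi$ is supercuspidal. By Lemma \ref{lem:bc} the same applies to every $\pi_f$. Hence $\rec(\pi)$ is irreducible over every $K_f$, that is, totally ramified.

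It follows that $\pi$ has no non-trivial unramified self-twist, so it is irreducible on $G(K)^0$. Twist it to be unitary, and let $v_0$ be a unit eigenvector. By (b), the vectors $\pi(h)v_0$ for $h\in G(K)^0/H(\kappa)$ are orthonormal, and by irreducibility they span $\pi$. This gives (i), and (ii) follows from Lemma \ref{lem:bc}.

An intertwining element can be moved within its $U_r$-coset into some $G(K_f)^0$. So $P\sim P'$ if and only if the irreducible representations $\cind\theta_f$ and $\cind\theta'_f$ of $G(K_f)^0$ are isomorphic for some $f$. This gives (iii).
\end{proof}

For $x\in X_{n,r}(\kappa)$ this defines the representation $\pi_x$ of the introduction.

For the converse we use the theory of Bushnell and Kutzko \cite{BK}, with their notation. A totally ramified supercuspidal representation of $G(K)$, $n\geq2$, contains a simple character $\theta\in\Cc(\fA,0,\beta)$ of $H^1(\beta)=1+\mathfrak H^1$. Here $[\fA,s,0,\beta]$ is a simple stratum, $E=K[\beta]$ is totally ramified of degree $n$, and $s/n$ is the depth. The intertwining set of $\theta$ is the group $\bJ=E^\times J^1\subset\fK$, where $J^1=1+\mathfrak J^1=\bJ\cap I^1$. The representation is compactly induced from an extension $\boldsymbol\lambda$ to $\bJ$ of the unique irreducible representation of $J^1$ containing $\theta$, and all representations so induced are supercuspidal \cite[(3.3.2), (5.1.1), \S6.2, (8.4.1)]{BK}.

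\begin{proposition}\label{prop:exist}
Every totally ramified supercuspidal representation $\pi$ of depth at most $r-1$ contains the character of a supercuspidal pair of level $r$ defined over $\kappa$. The pair can be chosen so that $H^+\subset I^1$ and all its intertwining elements in $G(K)$ lie in $\fK$.
\end{proposition}
\begin{proof}
The case $n=1$ is clear, so let $n\geq2$.

\noindent{\bf Step 1:} Let $[\fA,s,0,\beta]$ be any simple stratum on $\fA$, and let $\theta\in\Cc(\fA,0,\beta)$. As $\fA$ is an Iwahori order, $K[\beta]$ is totally ramified. So the stratum stays simple over $K_f$, with the same defining sequence, and $\mathfrak H,\mathfrak J$ commute with the extension of scalars. We claim that $\theta$ comes from a multiplicative local system on $1+\mathfrak H^1\otimes\Ob$ such that each $\theta_f$ is a simple character for this stratum over $K_f$. (The additive character of $K_f$ is $\psi\circ\Tr$, where $\psi$ is the one used over $K$.)

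We use induction along the defining sequence. Let $j=-k_0(\beta,\fA)$ and let $\gamma$ be the next approximation to $\beta$. If $\beta$ is minimal, take instead $j=s$ and $\gamma=0$. Let $\mathfrak B$ be the centralizer of $\beta$ in $\fA$. Then $H^1(\beta)=AV$ with $A=U^1(\mathfrak B)$ and $V=H^{[j/2]+1}(\beta)$. By definition \cite[(3.2.1), (3.2.3)]{BK}, a character is simple if and only if
\begin{itemize}
\item on $A$ it factors through the determinant over $K[\beta]$;
\item it is fixed by the normalizer of $\mathfrak B$;
\item on $V$ it equals $\theta'\psi_{\beta-\gamma}$, where $\theta'$ is a simple character for $\gamma$ (trivial if $\gamma=0$).
\end{itemize}
Moreover $\theta'$ extends to an element of $\Cc(\fA,0,\gamma)$, and every such product $\theta'\psi_{\beta-\gamma}$ is fixed by the normalizer of $\mathfrak B$ \cite[(3.2.5), (3.3.18)]{BK}.

The characters $\theta|_A$ and $\psi_{\beta-\gamma}$ factor through connected commutative groups. So they come from multiplicative local systems whose trace functions over $\kappa_f$ have the same form. The induction hypothesis applies to $\theta'$. Lemma \ref{lem:mult}(iii) now glues the local systems on $A$ and $V$, and each $\theta_f$ satisfies the three conditions.

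\noindent{\bf Step 2:} Apply this to a simple character in $\pi$; it is trivial on $U_r$. We have $\mathfrak J^1\mathfrak J^1\subset\mathfrak H^1$. The pairing $\theta([1+u,1+v])=\psi(\tr\beta(uv-vu))$ on $\mathfrak J^1/\mathfrak H^1$ is non-degenerate (\cite[(3.4.1)]{BK}, \cite[\S6]{BH99}). It comes from a symplectic form over $\kappa$. Let $\fh\subset\mathfrak J^1$ be the inverse image of a Lagrangian subspace.

Choose a flag $\mathfrak H^1=\fh_0\subset\fh_1\subset\dots\subset\fh$ with $\fh_i=\fh_{i-1}+\Oc_Ku_i$. We extend the local system one step at a time. Take $V=1+\fh_{i-1}$ and the commutative group $A=1+u_i\Oc_K[u_i]$. Extend the character from $(A\cap V)(\kappa)$ to $A(\kappa)$, and apply Lemma \ref{lem:mult}(iii); the invariance hypothesis holds because $\fh$ is isotropic. Finally, extend to $H=\G_m\times(1+\fh)$ by the central character of $\pi$. An irreducible Heisenberg representation contains every extension of its central character to a maximal isotropic subgroup. So $\pi$ contains the character of this pair.

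\noindent{\bf Step 3:} An element of $G(K_f)^0$ intertwining the pair intertwines the simple character $\theta_f$, so it lies in $\kappa_f^\times J^1(\kappa_f)$. Since the subspace is Lagrangian, it lies in $H(\kappa_f)$. This gives (b). Next, $\cind_{H(\kappa_f)}^{G(K_f)^0}\theta_f$ is the restriction of a supercuspidal representation. It has no coinvariants under the unipotent radical $N$ of a proper parabolic subgroup of $G(K_f)$, so $\theta_f$ is non-trivial on $H(\kappa_f)\cap N$. This gives (a), which only needs to be checked modulo $t^r$. The last assertion holds because $\bJ\subset\fK$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}
\subsection{Proof of Theorem \ref{thm:main1}}
In this subsection $\kappa$ runs over all finite fields of characteristic $p$, and $K=K_a$ with $a\in\Sb(\kappa)$. All bounds are independent of $\kappa$ and $a$. We use the notions of Frobenian set and trace function from Appendix \ref{app:frob}. By Proposition \ref{prop:frob}, a first-order statement about finitely many digits, built from Frobenian conditions, is Frobenian. An integral over a bounded set of a function of boundedly many digits is a finite sum, so it takes trace functions to trace functions.

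The character $\theta_x$ of $P_x$ is $\psi_0(p^{-l}\Tr\sum b_i[u_i])$, which is a Frobenian function of $x$ and its argument. We now let $\psi$ denote a character of $K$ which is trivial on $\Oc_K$ and non-trivial on $t^{-1}\Oc_K$, and put $\eps(V)=\eps(\frac12,V,\psi)$. Only the restriction of $\psi$ to $t^{-j}\Oc_K$, for a bounded $j$, will be used. This restriction has the form $\sum[u_i]t^{-i}\mapsto\psi_0(p^{-j}\Tr\sum c_i[u_i])$ with $c_i\in W_j(\kappa)$, and the tuples $(c_i)$ which occur form a Frobenian set. So we can treat $\psi$ as one more parameter.

The characters of $\kappa^\times$ do not form a bounded family, and we handle them by a Mellin transform. Let $Q=\kappa^\times\times\Z$, and write its unitary characters as $\nu=(\omega,z)$. A \emph{Mellin function} is a function of $\nu$ and the parameters of the form $\sum_{c\in Q}A(c)\nu(c)$. Here $A$ is a trace function of $c$ and the parameters, and the $\Z$-component of $c$ is bounded. Mellin functions are stable under products and under summation over parameters.

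A \emph{Frobenian monomial} is a function $\eps_0\nu(c)$, where $\eps_0$ lies in a fixed finite subset of $\ql^\times$, the $\Z$-component of $c$ is bounded, and $(\eps_0,c)$ has Frobenian graph. We use the same terms for two variables $\nu,\nu'$. The following facts will be used; the first is Proposition \ref{prop:frob}(iii) applied to $A$.
\begin{itemize}
\item[(M1)] A Mellin function which for each parameter has the form $\eps_0\nu(c)$, with $\eps_0$ in a fixed finite subset of $\ql^\times$, is a Frobenian monomial.
\item[(M2)] The set of parameters at which two Frobenian monomials agree for all $\nu$ is Frobenian.
\end{itemize}

\subsubsection{The Galois side}
Let $\widetilde Y_{n,B}$ be the Frobenian set of triples $\eta=(y,F,\varpi)$. Here $y\in Y_{n,B}(\kappa)$, the subfield $F$ of the splitting field of $\sigma_y$ is as in (\ref{eq:clifford}), and $\varpi$ is a uniformizer of $F$ taken modulo $\varpi^2$. Let $\chi_\nu$ be the tame character of $F^\times$ with
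\[
\chi_\nu(\varpi)=z,\qquad \chi_\nu([u])^{\dim\sigma_y^F}=\omega(u).
\]
This makes sense because $\dim\sigma_y^F$ is a power of $p$. Put $\sigma_{\eta,\nu}=\ind_F(\sigma_y^F\otimes\chi_\nu)$. The constituent $\sigma_y^F$ is understood to be part of the choice of $F$. For fixed $\sigma_y$ and $\nu$, different choices of $(F,\varpi)$ give representations that differ by an unramified twist.

\begin{lemma}\label{lem:galois}
(i) For $u\in K^\times$ of bounded valuation, $\det\sigma_{\eta,\nu}(u)$ is a Frobenian monomial.

(ii) If $m<n$, then $\eps(\sigma_{\eta,\nu}\otimes\sigma_{\eta',\nu'})$ is a Frobenian monomial on $\widetilde Y_{n,B}\times_{\Sb}\widetilde Y_{m,B'}$.
\end{lemma}
\begin{proof}
{\bf Step 1:} The reciprocity map of a bounded Galois extension $L/E$ has Frobenian graph, on elements of bounded valuation. We use Neukirch's description of it. Let $d=[L:E]$, and replace $L$ by its compositum with the unramified extension of $E$ of degree $d$. Then $\gal(L/E)$ has exponent $d$ and the residue degree is $d$.

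Consider the elements $\gamma$ which induce the Frobenius on the residue field. This is a Frobenian condition, and these elements generate $\gal(L/E)$. For such a $\gamma$, the extension $L/L^\gamma$ is unramified with Frobenius $\gamma$. So the norm to $E$ of a uniformizer of $L^\gamma$ is sent to $\gamma$. The kernel of the reciprocity map is $\nm L^\times$. Together these facts describe the graph by a first-order statement about finitely many digits. Statement (i) follows.

\noindent{\bf Step 2:} Let $V$ be a representation of a finite local Galois group on which wild inertia has no invariants. Then $V$ is an integral combination of representations induced from \emph{wildly ramified} characters (cf.\ \cite{DH}). Indeed, we may assume that $V$ is irreducible and faithful. Let $Z$ be the centre of the wild inertia subgroup. Then $V$ is induced from the stabilizer of a non-trivial character $\lambda$ of $Z$. Modulo $\ker\lambda$, the group $Z$ is central in this stabilizer. Apply Brauer's theorem there, and take the $\lambda$-isotypic part of each term.

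For a wildly ramified character $\alpha$ of $E^\times$, of finite order and conductor $j$, choose $c_\alpha\in E^\times$ with $\alpha(1+u)=\psi(\Tr(u/c_\alpha))$ for $u\in\mathfrak m_E^{j-1}$. Its class modulo $1+\mathfrak m_E$ is unique. By \cite[\S1]{Tate}, $\eps(\alpha)$ is a root of unity, and $\eps(\alpha\chi)=\chi(c_\alpha)\eps(\alpha)$ for all tame $\chi$. For bounded data, $\eps(\alpha)$ lies in a fixed cyclotomic field and so has bounded order.

\noindent{\bf Step 3:} Work in a bounded Galois extension $L/K$ which splits $\sigma_y$ and $\sigma_{y'}$. Mackey's formula, (C2) and Step 2 give
\[
\sigma_{\eta,\nu}\otimes\sigma_{\eta',\nu'}=\sum_i n_i\ind_{E_i}\big(\alpha_i\cdot(\chi_\nu\circ\nm_{E_i/F})\cdot(\chi_{\nu'}\circ\nm_{E_i/F'})\big).
\]
Here each $E_i\subset L$ comes with embeddings of $F$ and $F'$, and $\alpha_i$ is wildly ramified. The expression depends only on finite group-theoretic data, for which there are finitely many possibilities. The Langlands constants of the extensions $E_i/K$ are fourth roots of unity. Hence the $\eps$-factor equals
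\[
\eps_0\cdot\chi_\nu\Big(\prod_i\nm_{E_i/F}(c_{\alpha_i})^{n_i}\Big)\cdot\chi_{\nu'}\Big(\prod_i\nm_{E_i/F'}(c_{\alpha_i})^{n_i}\Big),
\]
where $\eps_0=\eps(\sigma_y\otimes\sigma_{y'})$ lies in a fixed finite set. The two products have Frobenian graphs, by Step 1.

Finally, Brauer's theorem in dimension zero writes $\eps_0$ as a quotient of products of abelian $\eps$-factors. These are Gauss sums, so by Step 1 they are nowhere vanishing trace functions. By Proposition \ref{prop:frob}(iii), $\eps_0$ is Frobenian. The auxiliary choice of $L$ is removed by projection.
\end{proof}

\subsubsection{The automorphic side}
In this part we write $H$ and $H^+$ for their groups of $\kappa$-points. Let $\widetilde X_{n,r,M}$ be the Frobenian set of triples $\xi=(x,g,\zeta)$, where
\begin{itemize}
\item $x\in X_{n,r}(\kappa)$ and $H^+\subset I^1$;
\item $g\in\fK$, taken modulo $t^{r+1}$, intertwines $\theta_x$ and satisfies $\val\det g=1$;
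\item $\zeta\in\ql^\times$ satisfies $\zeta^M=1$.
\end{itemize}
Let $\nu=(\omega,z)$, and let $\theta$ be the character $\omega\boxtimes\theta_x$ of $H=\kappa^\times\times H^+$. Give $H$ volume $1$, and let $q^d$ be the volume of $HgH$. Let $\sT$ be the element of the Hecke algebra of $\theta$ supported on $HgH$ with
\[
\sT(h_1gh_2)=q^{-d/2}\theta(h_1h_2)^{-1}.
\]
By condition (b), an element of this algebra supported in $G(K)^0$ is a scalar. Evaluating at $1$, we find $\sT^*\sT=\sT\sT^*=1$. By Proposition \ref{prop:type} there is a unique irreducible representation $\pi_{\xi,\nu}$ containing $\theta$ such that $\sT$ acts on the $\theta$-eigenline by $\zeta z$. It is unitary.

Let $\phi_{\xi,\nu}$ be the matrix coefficient of a unit vector in that line. Applying (b) again, we get
\begin{equation}\label{eq:spherical}
\phi_{\xi,\nu}(h)=(\zeta z)^j\,\sT^{-j}(h^{-1}),\qquad j=\val\det h.
\end{equation}
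So $\phi_{\xi,\nu}$ is a Mellin function on every bounded set. Its support is bounded modulo the centre.

\begin{lemma}\label{lem:homog}
(i) The central character of $\pi_{\xi,1}$ takes the value $\zeta^nc$ at $t$, where $c^{4p^l}=1$.

(ii) There is a $B$, depending only on $n,r,M$, such that for each $\xi\in\widetilde X_{n,r,M}$ some $\eta\in\widetilde Y_{n,B}$ satisfies $\rec(\pi_{\xi,\nu})\cong\sigma_{\eta,\nu}$ for all $\nu$.
\end{lemma}
\begin{proof}
By (\ref{eq:spherical}), $c=\sT^{-n}(t^{-1})=q^{-nd/2}c_0$ with $c_0\in\Z[\mu_{p^l}]$, and $|c|=1$. So $c_0\bar c_0$ is a power of $p$. Only one prime of $\Q(\mu_{p^l})$ lies above $p$, hence $c^2=c_0/\bar c_0$ is a unit. All its conjugates have absolute value $1$, so it is a root of unity in $\Q(\mu_{p^l})$. This proves (i).

By (i) and Lemma \ref{lem:Y}, we have $\rec(\pi_{\xi,1})=\sigma_y$ for some $y\in Y_{n,B}(\kappa)$. Statement (ii) is now clear for $n=1$. For $n\geq2$, write $\pi_{\xi,1}=\cind_{\bJ}\boldsymbol\lambda$. View a tame character $\chi$ of $E^\times$ as a character of $\bJ/J^1$, and put $\pi^\chi=\cind_{\bJ}(\boldsymbol\lambda\otimes\chi)$. We use the theorem of Bushnell and Henniart that $\rec$ preserves internal twisting \cite[Ch.~7, Homogeneity Theorem]{BH14}. In our case it says that $F$ can be identified with the maximal tame subextension of $E/K$ in such a way that
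\begin{equation}\label{eq:homog}
\rec(\pi^{\chi\circ\nm_{E/F}})=\ind_F(\sigma_y^F\otimes\chi)\qquad\text{for all tame characters }\chi\text{ of }F^\times.
\end{equation}

The $\theta_x$-eigenline of $\cind_{\bJ}\boldsymbol\lambda$ is spanned by a function $v$ supported on one double coset $\bJ g_0H^+$. The group $\bJ\cap g_0H^+g_0^{-1}$ is pro-$p$, so it lies in $J^1$. Therefore the same value at $g_0$ defines an $H^+$-eigenvector $v^\chi\in\pi^\chi$.

Now $(\sT v^\chi)(g_0)$ is a combination, with coefficients independent of $\chi$, of the values $v^\chi(g_0h)$ for $h\in H^+gH^+$. Such a value is non-zero only if $g_0h\in jg_0H^+$ for some $j\in\bJ$. This happens at least once, because $\zeta\neq0$. Then $j$ and $g_0^{-1}jg_0$ both lie in $\fK$, and their determinant has valuation $1$. Such an element is a uniformizer of a totally ramified field of degree $n$, so it determines the lattice chain that it shifts. Hence $g_0\in\fK$.

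It follows that all the $j$ which occur are congruent to $g_0gg_0^{-1}$ modulo $I^1$. They have a single class $j_0$ in $\bJ/J^1=E^\times/(1+\mathfrak m_E)$, and $\sT v^\chi=\chi(j_0)\zeta v^\chi$. Take $\varpi=\nm_{E/F}(j_0)$. Then $\pi_{\xi,\nu}=\pi^{\chi_\nu\circ\nm_{E/F}}$, and (\ref{eq:homog}) gives (ii).
\end{proof}

\begin{lemma}\label{lem:auto}
(i) For $u\in K^\times$ of bounded valuation, the central character of $\pi_{\xi,\nu}$ at $u$ is a Frobenian monomial.

(ii) If $m<n$, then $\eps(\pi_{\xi,\nu}\times\pi_{\xi',\nu'})$ is a Frobenian monomial on $\widetilde X_{n,r,M}\times_{\Sb}\widetilde X_{m,r',M'}$.
\end{lemma}
\begin{proof}
By Lemmas \ref{lem:homog}(ii) and \ref{lem:galois}, for each parameter both functions are monomials, with coefficient in a fixed finite set. By (M1) it is enough to show that they are Mellin functions, possibly after adding auxiliary parameters. For (i) this is (\ref{eq:spherical}). For (ii) we use the functional equation. Write $\pi=\pi_{\xi,\nu}$ and $\tau=\pi_{\xi',\nu'}$. Let $N_j\subset\GL_j(K)$ be the upper unitriangular group, with its generic character defined by $\psi$.

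\noindent{\bf Step 1:} We construct a Whittaker function of bounded level (cf.\ \cite{BH98}). The conductor of $\pi$ is at most $nr$. By the theory of newvectors \cite{JPSS81}, the Whittaker functional is non-zero on the $U_{nr}$-fixed vectors. By Proposition \ref{prop:type} and Lemma \ref{lem:bound}(ii), these are combinations of translates of the $\theta$-eigenvector by bounded elements $h\in G(K)^0$. So for some bounded $h$ we have
\[
\theta(h^{-1}uh)=\psi(u)\qquad\text{for all }u\in N_n\cap hHh^{-1}=N_n\cap hH^+h^{-1}.
\]
This is a Frobenian condition which does not involve $\nu$, and we add $h$ to the parameters. Normalize $du$ so that this intersection has volume $1$, and put
\[
W_0(g')=\int_{N_n}\phi_{\xi,\nu}(h^{-1}ug'h)\psi(u)^{-1}du.
\]
This is a Whittaker function of $\pi$. On $G(K)^0$ the function $\phi_{\xi,\nu}$ is $\theta$ extended by zero, so $W_0(1)=1$. Moreover $W_0$ has the following properties:
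\begin{itemize}
\item[($*$)] it is right invariant under $U_R$ for a bounded $R$, its support is bounded modulo $K^\times N_n$, and it is a Mellin function on every bounded set.
\end{itemize}
In the same way we get a Whittaker function $W'$ of $\tau$ with respect to $\psi^{-1}$, with $W'(1)=1$.

\noindent{\bf Step 2:} We shrink the support by averaging, as for Howe vectors. For $v\in K^j$, let $u_j(v)\in N_n$ have $v$ above the diagonal in column $j+1$ and no other off-diagonal entries. For $j=1,\dots,m$, choose a bounded $R_j$ such that $W_{j-1}$ and $W'$ have level $R_j$. Using the probability measure, put
\[
W_j(g')=\int_{(t^{-R_j}\Oc_K)^j}W_{j-1}(g'u_j(v))\psi(-v_j)\,dv.
\]
These functions again satisfy ($*$). For $g'\in\GL_j(K)$, we have $W_j(g')=W_{j-1}(g')$ if the last row of $g'$ is congruent to $(0,\dots,0,1)$ modulo $t^{R_j}$, and $W_j(g')=0$ otherwise.

Let $\Delta$ be the set of lower triangular $m\times m$ matrices whose $j$-th row is congruent modulo $t^{R_j}$ to that of the identity, for each $j$. By induction on $j$, the restriction of $W=W_m$ to $\GL_m(K)$ is supported on $N_m\Delta$ and equals $1$ on $\Delta$. Give the image of $U_1$ in $N_m\backslash\GL_m(K)$ volume $1$. Then the Rankin--Selberg integral $\Psi$ of $W$ and $W'$ is the volume of the image of $\Delta$, which is a fixed power of $q$.

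\noindent{\bf Step 3:} Let $w_j$ be the antidiagonal permutation matrix of size $j$. Put $\widetilde W(g')=W(w_n{}^tg'^{-1})$, and define $\widetilde W'$ in the same way. The $L$-factors are trivial because $m<n$. The functional equation \cite[Thm.~2.7]{JPSS83} therefore reads
\[
\omega'(-1)^{n-1}\eps(\pi\times\tau)\,\Psi=\iint\widetilde W\left(\begin{pmatrix}g'&&\\ v&1_{n-m-1}&\\&&1\end{pmatrix}\begin{pmatrix}1_m&\\&w_{n-m}\end{pmatrix}\right)\widetilde W'(g')\,|\det g'|^{\frac{1-n+m}2}\,dv\,dg',
\]
where $g'\in N_m\backslash\GL_m(K)$ and $v$ runs over the $(n-m-1)\times m$ matrices.

On the support of the integrand, the first matrix is bounded modulo $K^\times N_n$. Its last row shows that it is bounded modulo $N_n$. The maximal minors of its last $n-m$ rows are left $N_n$-invariant and include the entries of $v$, up to sign. So $v$ is bounded, and then $g'$ is bounded modulo $N_m$. By the Iwasawa decomposition, the integral is a finite sum over boundedly many digits. Hence it is a Mellin function.
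\end{proof}

\subsubsection{Induction on the dimension}
\begin{proposition}\label{prop:main}
For all $n,r,M,B$, the set $D_n$ of $(\xi,\eta)\in\widetilde X_{n,r,M}\times_{\Sb}\widetilde Y_{n,B}$ such that $\rec(\pi_{\xi,\nu})\cong\sigma_{\eta,\nu}$ for all $\nu$ is Frobenian.
\end{proposition}
\begin{proof}
For $n=1$ this follows from Lemmas \ref{lem:galois}(i) and \ref{lem:auto}(i). Let $n\geq2$, and assume the result in smaller dimensions. As in Appendix \ref{app:conv}, write $\sigma\approx\sigma'$ if $\det\sigma=\det\sigma'$ and $\eps(\sigma\otimes\rho)=\eps(\sigma'\otimes\rho)$ for all unitary totally ramified $\rho$ of dimension less than $n$.

\noindent{\bf Step 1:} We show that the following two sets are Frobenian, for any values of the bounds:
\[
D'=\{(\xi,\eta):\rec(\pi_{\xi,\nu})\approx\sigma_{\eta,\nu}\text{ for all }\nu\},\qquad
D''=\{(\xi,y):\rec(\pi_{\xi,1})\approx\sigma_y\}.
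\]
By Deligne and Henniart \cite[Thm.~4.6]{DH}, if $\det\sigma=\det\sigma'$ and the slope of $\rho$ exceeds twice the slopes of $\sigma$ and $\sigma'$, then $\eps(\sigma\otimes\rho)=\eps(\sigma'\otimes\rho)$. So it suffices to test with $\rho$ of slope at most $r'-1$, where $r'=2\max(r,B)+1$.

Let $\rho$ be such a representation, of dimension $m<n$, and choose a pair for $\rec^{-1}(\rho)$ as in Proposition \ref{prop:exist}. Since $\rec^{-1}(\rho)$ is irreducible on $\GL_m(K)^0$, some element whose determinant has valuation $1$ intertwines this pair. Hence $\rho=\rec(\pi_{\xi',\nu'})$ for some $\xi'\in\widetilde X_{m,r',1}$ and some $\nu'$. By Lemma \ref{lem:homog}(ii), there is an $\eta'\in\widetilde Y_{m,B'}$ with $(\xi',\eta')\in D_m$, where $B'$ is bounded.

Thus $(\xi,\eta)\in D'$ if and only if the central character of $\pi_{\xi,\nu}$ equals $\det\sigma_{\eta,\nu}$ for all $\nu$, and
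\[
\eps(\pi_{\xi,\nu}\times\pi_{\xi',\nu'})=\eps(\sigma_{\eta,\nu}\otimes\sigma_{\eta',\nu'})\qquad\text{for all }m<n,\ (\xi',\eta')\in D_m\text{ and }\nu,\nu'.
\]
This is Frobenian by Lemmas \ref{lem:galois} and \ref{lem:auto}, (M2) and the induction hypothesis. Putting $\nu=1$, we get the same conclusion for $D''$.

\noindent{\bf Step 2:} Put $M'=4np^lB!$. Let $\xi=(x,g,\zeta)$ and $\eta=(y,F,\varpi)$. We claim that $(\xi,\eta)\in D_n(\kappa)$ if and only if
\begin{itemize}
\item[(1)] $(\xi,\eta)\in D'(\kappa)$, and
\item[(2)] for each $f<n$ there is a $\zeta'\in\mu_{M'}$ with $((x,g,\zeta'),y)\in D''(\kappa_f)$.
\end{itemize}
By Proposition \ref{prop:frob}(ii), this will complete the proof.

By Lemma \ref{lem:bc}, as $\zeta'$ runs over the unit circle, the representations defined over $\kappa_f$ by $(x,g,\zeta')$ are the unitary unramified twists of the base change of $\pi_{\xi,1}$. By Lemma \ref{lem:homog}(i), whose proof applies to any such $\zeta'$, those with central character $\det\sigma_y|_{W_{K_f}}$ have $\zeta'\in\mu_{M'}$. So (1) and (2) are necessary.

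Conversely, (1), (2) and Proposition \ref{prop:conv} give $\rec(\pi_{\xi,1})\cong\sigma_y$. By Lemma \ref{lem:homog}(ii), for each $\nu$ the representations $\rec(\pi_{\xi,\nu})$ and $\sigma_{\eta,\nu}$ then differ by an unramified twist. By (1) and Lemma \ref{lem:gcd}, this twist is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Take $M=4np^lB!$. By Propositions \ref{prop:type} and \ref{prop:exist} and Lemma \ref{lem:homog}, a $\kappa$-point $(x,y)$ satisfies $\sigma(P_x)\cong\sigma_y$ on inertia if and only if there is a point $((x',g,\zeta),(y,F,\varpi))\in D_n(\kappa)$ with $P_{x'}\sim P_x$. By Proposition \ref{prop:main} and Lemma \ref{lem:X}, this condition is Frobenian. By Proposition \ref{prop:type}(ii) it is unchanged when $\kappa$ is enlarged. So it is constructible, by Proposition \ref{prop:frob}(iv).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main2}}
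Write $C_{r,B}$ for the set given by Theorem \ref{thm:main1}. We write $\varphi(P)$ for $\varphi(\Ac(P))$.

\begin{theorem}\label{thm:precise}
There is a unique family of bijections $\varphi:\CSsc(\GL_{n,\K})\to\Irr_n(\gal_{\K})$, for all $\K$ of residue characteristic $p$, with the following properties.
\begin{itemize}
\item[(i)] If $\Mc\in\CS(L^+\G_m)$ corresponds to $\chi$ under (\ref{eq:serre}), then $\varphi(H,\Lc\otimes\det^*\Mc)=\varphi(H,\Lc)\otimes\chi$.
\item[(ii)] The condition $\varphi(P_x)\cong\sigma_y$ defines a constructible subset of each $X_{n,r}\times_{\Sb}Y_{n,B}$.
\item[(iii)] If $P$ is defined over a finite field, then $\varphi(P)=\sigma(P)$.
\end{itemize}
It also has the following properties.
\begin{itemize}
\item[(iv)] It commutes with all embeddings of valued fields $\K\to\K'$ of ramification index one.
\item[(v)] For $n=1$ it is (\ref{eq:serre}). In general $\varphi(H,\Lc^{-1})$ is the dual of $\varphi(H,\Lc)$, and $\det\varphi(H,\Lc)$ corresponds to the restriction of $\Lc$ to the scalars.
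\end{itemize}
\end{theorem}
\begin{proof}
{\bf Step 1:} Choose a uniformizer, so that $\K=K_a$. Over finite fields the following statements hold.
\begin{itemize}
\item If $(x,y)\in C_{r,B}$ and $(x',y')\in C_{r',B'}$ lie over the same point of $\Sb$, then $P_x\sim P_{x'}$ if and only if $\sigma_y\cong\sigma_{y'}$ on inertia. This is Proposition \ref{prop:type}(iii).
\item For each $r$ there is a $B$ such that $C_{r,B}\to X_{n,r}$ is surjective. To see this, twist $\pi_x$ so that its central character is trivial at $t$, and apply Lemma \ref{lem:Y}.
\item The map $C_{B+1,B}\to Y_{n,B}$ is surjective. This is Proposition \ref{prop:exist}.
\end{itemize}
Each statement says that some constructible set has no points. By (L) they hold over $k$. Together with Proposition \ref{prop:sheaf}, they show that the sets $C_{r,B}(k)$ define a bijection $\varphi$ between the normalized objects on the two sides.

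\noindent{\bf Step 2:} Let $t'=\sum_{i\geq1}[u_i]t^i$ be another uniformizer, giving $a'\in\Sb$. Each $a'_i$, and each digit of the isomorphism $\Oc_{a'}\cong\Oc_a$, is a constructible function of finitely many digits. Consider the statement: if $(x',y')$ describes the same pair and the same representation as $(x,y)$, then both points or neither lie in $C_{r,B}$. It involves finitely many digits. It holds over finite fields, because $\rec$ does not depend on a uniformizer. By (L), $\varphi$ is independent of $t$.

An embedding as in (iv) preserves Teichm\"uller lifts and takes $t$ to a uniformizer. So it acts on $(a,x,y)$ through the embedding of residue fields. Since $C_{r,B}$ is defined over $\F_p$, this gives (iv) for normalized objects.

\noindent{\bf Step 3:} Under (\ref{eq:serre}), the tame characters of $\gal_{\K}$ correspond to the multiplicative local systems on $\G_m$. They form a divisible group. Twisting a pair by $\det^*\chi$, for a tame $\chi$, multiplies $\Lc|_{\G_m}$ by $\chi^n$ and does not change $\Lc|_{H^+}$. So every class of pairs is the twist of a unique normalized class, by a tame character which is unique up to $n$-torsion. By (C1) the same is true of $\Irr_n(\gal_{\K})$.

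Hence $\varphi$ extends uniquely to a bijection which commutes with tame twists. Properties (ii) and (iv) hold. So does (iii), because a pair defined over $\kappa$ is a tame twist of a normalized pair over some $\kappa_f$. Uniqueness follows from (L) and the same reduction.

\noindent{\bf Step 4:} It remains to check (i) and (v), and it is enough to do so for normalized objects. Let $\chi$ be a faithful character of the group of a cyclic $p$-extension $L/\K$. By Serre's construction \cite[\S2]{Ser61}, it corresponds to $\Mc$ if and only if the following holds. The sheaf $\nm_{L/\K}^*\Mc$ is trivial, and its trivialization identifies the stalks at $1$ and at $\gamma(\varpi_L)/\varpi_L$, both equal to $\Mc_1$, by the scalar $\chi(\gamma)^{\pm1}$. The sign is fixed by our conventions.

This is a condition on the connected components of an Artin--Schreier--Witt cover, so it is constructible. Over finite fields it agrees with $C_{r,B}$, by \cite[Thm.~1.3]{DW}. By (L), $\varphi$ is (\ref{eq:serre}) for $n=1$.

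The relations expressing twists, duals, restrictions to the scalars and determinants are constructible, by the arguments of \S\ref{sec:families}. The remaining assertions hold for $\rec$, so they follow from (L).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main3}}
\begin{proof}[Proof of Theorem \ref{thm:main3}]
Choose a pair $P$ for $\pi$ by Proposition \ref{prop:exist}, and put $\Ac(\pi)=\Ac(P)$. By Lang's theorem, the $\kappa_f$-points of $LG^\circ/H$ are $G(K_f)^0/H(\kappa_f)$. Extend $\theta_f$ by zero. The Grothendieck trace formula applied to (\ref{eq:sheaf}) gives
\[
\tr\big(\Fr^f,\Ac_R(P)_g\big)=\sum_{x\in G(K_f)^0/H(\kappa_f)}\int\theta_f(x^{-1}gux)\,de_R(u).
\]
The right side is the trace of $g\,e_R$ on $\cind_{H(\kappa_f)}^{G(K_f)^0}\theta_f$. By Lemma \ref{lem:bc} and Proposition \ref{prop:type}, this representation is the restriction of $\pi_f$.

The square commutes by Theorem \ref{thm:precise}(iii). Its right arrow is a bijection by Theorem \ref{thm:precise}(iv), applied to the automorphism $\Fr$ of $\K$. A $\Fr$-fixed element of $\Irr_n(\gal_{\K})$ has determinant of finite order, hence finite image. Since $W_K/\gal_{\K}\cong\Z$, it extends to $W_K$, uniquely up to unramified twist. So the bottom arrow is a bijection, and therefore so is the top arrow.
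\end{proof}

\appendix
\section{Frobenian sets and trace functions}\label{app:frob}
Let $X$ be a constructible set over $\F_p$. We consider functions of pairs $(\kappa,x)$, where $\kappa$ is a finite field and $x\in X(\kappa)$. They are required to depend on finitely many coordinates, so we may assume that $X$ has finite type. Two functions are identified if they agree for all large $\kappa$.

A function with finitely many values is \emph{Frobenian} if $X$ has a finite stratification by connected normal schemes, each with a finite Galois cover, such that the value at $(\kappa,x)$ depends only on the stratum and on the Frobenius class of $x:\operatorname{Spec}\kappa\to X$ in its cover. A set is Frobenian if its indicator function is. A \emph{trace function} is a $\ql$-linear combination of Frobenius traces of constructible $\ql$-sheaves on $X$, divided by a power of $q-1$.

\begin{proposition}\label{prop:frob}
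(i) Trace functions form a ring which contains $q^{\pm1/2}$ and the $\ql$-valued Frobenian functions. They are stable under pull-back and under summation over fibres.

(ii) Frobenian sets are stable under Boolean operations, inverse images and projections. If $D$ is Frobenian, then so is $\{(\kappa,x):(\kappa_f,x)\in D\}$.

(iii) Let $A_1,A_2$ be trace functions, with $A_2$ nowhere zero on a Frobenian set $D$. If $A_1/A_2$ takes finitely many values on $D$, then it is Frobenian on $D$.

(iv) Let $D$ be a set of pairs $(\kappa,x)$ such that $(\kappa,x)\in D$ if and only if $(\kappa_f,x)\in D$, for all $f$. If $D$ is Frobenian, then it is the set of points of a constructible subset of $X$.
\end{proposition}
\begin{proof}
Statement (i) is the Grothendieck trace formula, together with the fact that class functions on a finite group are combinations of characters.

In (ii) only projections need comment. This is the elimination theorem for Galois stratifications \cite{FS}, and we recall the reason. Suppose that $D$ is defined by a Galois cover $Z\to X$ and a set $\Delta$ of automorphisms, and let $X\to S$ be a morphism. A point $s$ lies in the image of $D$ if and only if $\Fr(z)=\gamma z$ for some $\gamma\in\Delta$ and $z\in Z_s(\bar\kappa)$. After stratifying $X$ and $S$, the geometric fibres $Z_s$ are perfections of smooth varieties, and their components form a finite \'etale cover of $S$. By the Lang--Weil estimate, for large $\kappa$ a solution exists if and only if some $\gamma^{-1}\Fr$ fixes a component. This is a Frobenian condition.

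For (iii), we modify the functions so that $A_1=0$ and $A_2=1$ outside $D$, and clear denominators. On each stratum of a suitable stratification, $A_1$ and $A_2$ are then given by regular class functions on the Zariski closure $\mathbf M$ of the monodromy group of a lisse sheaf. By Chebotarev's theorem, the Frobenius elements of the pairs $(\kappa,x)$ with $\kappa$ large are dense. So $\prod_c(A_1-cA_2)=0$ on $\mathbf M$, where $c$ runs over the values of the quotient. On each connected component of $\mathbf M$, one of the factors vanishes identically. Hence the quotient depends only on the Frobenius class in $\pi_0(\mathbf M)$.

For (iv), every point has trivial Frobenius class over a sufficiently divisible extension $\kappa_f$. So $D$ is a union of strata.
\end{proof}

\section{A converse theorem with totally ramified twists}\label{app:conv}
Let $\sigma,\sigma'$ be totally ramified representations of $W_K$ of dimension $n$. Write $\sigma\approx\sigma'$ if $\det\sigma=\det\sigma'$ and $\eps(\sigma\otimes\rho)=\eps(\sigma'\otimes\rho)$ for all unitary totally ramified $\rho$ with $\dim\rho<n$. This does not depend on $\psi$. Let $a(V)$ denote the Artin conductor. For unramified $\chi$ we have $\eps(V\otimes\chi)=\chi(t)^{a(V)}\eps(V)$. So the equality of $\eps$-factors extends to non-unitary $\rho$ and to all values of the complex variable.

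A special case of the next argument appears in \cite{BH02}.

\begin{lemma}\label{lem:gcd}
If $\chi$ is unramified and $\sigma\otimes\chi\approx\sigma$, then $\chi=1$.
\end{lemma}
\begin{proof}
The order $e$ of $\chi$ divides $n$ and all the conductors $a(\sigma\otimes\rho)$. We may assume that $n\geq2$. Let $\theta\in\Cc(\fA,0,\beta)$ be a simple character in $\pi=\rec^{-1}(\sigma)$. Choose a defining sequence $\beta=\gamma_0,\gamma_1,\dots,\gamma_m$, with jumps $r_i=-k_0(\gamma_{i-1},\fA)$. We stop as soon as $\gamma_m\in K$, taking $\gamma_m=0$ if $\gamma_{m-1}$ is minimal. Put $d_i=[K[\gamma_i]:K]$ and $n_i=n/d_i$, so that $n_0=1$ and $n_m=n$.

By \cite[(2.4.1), (2.2.8)]{BK}, $d_{i-1}/d_i$ is the ramification index of an element which is minimal over $K[\gamma_i]$ and has valuation $-r_i/n_i$ over that field. Hence
\begin{equation}\label{eq:gcd}
\gcd(r_i,n_i)=n_{i-1}.
\end{equation}

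For $i\geq1$, choose $\theta_i\in\Cc(\fA,0,\gamma_i)$ agreeing with $\theta$ on $H^{r_i+1}$. Let $\tau_i$ be a unitary supercuspidal representation of $\GL_{d_i}(K)$ containing the transfer of $\theta_i$; take $\tau_i=1$ if $\gamma_i=0$. It is totally ramified, and $d_i<n$. The restrictions of $\theta$ and $\theta_i$ to the groups $H^{r_i}$ do not intertwine, since they are simple characters of different degrees \cite[(3.5.1), (3.5.11)]{BK}. So $\gamma_i$, at level $r_i$, is a best common approximation to $\pi$ and $\tau_i$. The conductor formula \cite[Thm.~6.5]{BHK} gives
\[
a(\pi\times\tau_i^\vee)=nd_i\Big(1+\frac{\mathfrak c(\gamma_i)}{d_i^2}+\frac{r_i}{nd_i}\Big)=nd_i+n_i\,\mathfrak c(\gamma_i)+r_i,
\]
where $\mathfrak c(\gamma_i)$ is an integer, equal to $0$ if $\gamma_i\in K$. If $e$ divides $n_i$, it therefore divides $r_i$, and by (\ref{eq:gcd}) it divides $n_{i-1}$. By descending induction, $e$ divides $n_0=1$.
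\end{proof}

\begin{proposition}\label{prop:conv}
Suppose that $\sigma\approx\sigma'$, and that for each $f<n$ there is an unramified character $\chi_f$ with $\sigma|_{W_{K_f}}\otimes\chi_f\approx\sigma'|_{W_{K_f}}$. Then $\sigma\cong\sigma'$.
\end{proposition}
\begin{proof}
Comparing determinants, we get $\chi_f^n=1$. Let $\rho$ be a totally ramified representation of $W_K$ with $\dim\rho<n$. Since $\eps$-factors are inductive in dimension zero,
\[
\eps\big((\sigma-\sigma')\otimes\rho|_{W_{K_f}}\big)=\prod_{\lambda}\eps\big((\sigma-\sigma')\otimes\rho\otimes\lambda\big)=1,
\]
where $\lambda$ runs over the unramified characters with $\lambda^f=1$. Hence $\chi_f(t)^{a(\sigma\otimes\rho)}=1$ for all such $\rho$. Lemma \ref{lem:gcd}, applied over $K$ to the unramified character with value $\chi_f(t)$ at $t$, shows that $\chi_f=1$.

Every irreducible representation $\rho$ of $W_K$ of dimension less than $n$ is induced from a totally ramified representation of some $W_{K_f}$ with $f<n$. By inductivity, $\sigma\otimes\rho$ and $\sigma'\otimes\rho$ have the same $\eps$-factor for all these $\rho$. For $n\geq2$, Henniart's converse theorem \cite{Hen93} says that a supercuspidal representation of $\GL_n(K)$ is determined by its $\eps$-factors against the supercuspidal representations of $\GL_m(K)$ for $m<n$. So $\sigma\cong\sigma'$. The case $n=1$ is trivial.
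\end{proof}

\end{document}
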